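\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tr}{\mathsf T}

\begin{document}

\title{Two-color van der Waerden numbers outgrow the exponential of every polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w(k)$ denote the \emph{van der Waerden number}, the least $N$ for which $\{1,\ldots,N\}$ cannot be split into two sets free of $k$-term arithmetic progressions. We show that $w(k)>2^{k^{(\log_2k)/100}}$ for all large $k$. This disproves Graham's conjecture that $w(k)<2^{k^2}$. The previous record, due to OpenAI, had the form $k^{ck}$. We construct an orbit on a nilmanifold that takes a very long time to return near its starting point, and then color small boxes of the nilmanifold at random.
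\end{abstract}

\section{Introduction}

By a theorem of van der Waerden \cite{vdW}, for each $k$ there is an $N$ such that, however $\{1,\ldots,N\}$ is colored with two colors, some $k$-term arithmetic progression ($k$-AP) is monochromatic. The least such $N$ is denoted by $w(k)$.

Erd\H{o}s and Rado \cite{ER} used a random coloring to show that $w(k)$ grows at least exponentially. Berlekamp \cite{Ber} proved that $w(p+1)>p2^p$ when $p$ is prime, and Kozik and Shabanov \cite{KS} proved that $w(k)=\Omega(2^k)$. In August 2026, Campos, Fox, and Schildkraut \cite{CFS} obtained $w(k)\geq(1-o(1))k2^{k-1}$ by combining several of Berlekamp's colorings.

Erd\H{o}s \cite{Erd} asked whether $w(k)^{1/k}\to\infty$. Fox and Hunter \cite{FH} established the analogous statement for three colors. OpenAI \cite{OAI} then answered the question itself by proving that $w(k)>k^{ck}$ for $c=10^{-5}$ and all large $k$. To our knowledge this was the best lower bound until now.

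The best upper bound, due to Gowers \cite{Gow}, is a tower of five twos with $k+9$ on top. Graham \cite{Gra} conjectured that in fact $w(k)<2^{k^2}$ for all $k$, and attached a \$1000 prize to the problem.

We show that Graham's conjecture is false, and that it remains false when $k^2$ is replaced by any polynomial in $k$. All logarithms in this paper are to base two.

\begin{thm}\label{main}
For all sufficiently large $k$,
\[w(k)>2^{k^{(\log k)/100}}.\]
\end{thm}

The proof uses several earlier ideas. As in \cite{OAI}, we give each integer a geometric label, color the labels at random, and take a union bound over the label sequences of progressions, which are counted by hyperplane arrangements. Controlling many coordinates through the sum of their squares is the idea of Behrend \cite{Beh}, and iterating this step while the degree doubles is that of Rankin \cite{Ran}. Unitriangular matrices modulo integer ones are a standard model of a nilmanifold; see \cite{BL,HSY} for their connection with bracket polynomials and multiple recurrence. The main new ingredient is a way to carry out Rankin's iteration by homomorphisms between such matrix groups, with each step only about doubling the size of the matrices.

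\medskip
\noindent\textbf{AI Use.} The construction, the proofs, and the text of this paper were produced by an AI model.

\section{The proof}

We begin with some notation. Let $U_n$ be the group of real upper triangular $n\times n$ matrices with ones on the diagonal, and let $\Gamma_n$ be its subgroup of integer matrices. For a matrix or vector $Z$, let $|Z|$ be the sum of the absolute values of its entries, so that $|ZZ'|\leq|Z||Z'|$. For a vector or number $y$, let $\|y\|$ be the minimum of $|y-z|$ over integral $z$. The corresponding quantity for $g\in U_n$ is
\[\rho(g)=\min_{\gamma\in\Gamma_n}|g\gamma-I|.\]
A map $g\colon\ZZ\to U_n$ is \emph{homogeneous}, of \emph{size} $n$ and \emph{height} $m$, if there are integers $0=\ell_1\leq\cdots\leq\ell_n=m$, called \emph{levels}, and reals $\theta_{ab}$ such that, for all $a<b$ and $x\in\ZZ$,
\[g(x)_{ab}=\begin{cases}\theta_{ab}\,x^{\ell_b-\ell_a}&\text{if }\ell_a<\ell_b,\\0&\text{if }\ell_a=\ell_b.\end{cases}\]

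Our first lemma turns a small family of homogeneous maps with no early common return into a coloring.

\begin{lemma}\label{coloring}
Let $k,m,n\geq2$ and $F\geq1$ be integers with $k\geq7Fn^2m^5\log k$, and let $N\geq k$ be prime. Let $\mathcal G$ be a family of at most $F$ homogeneous maps, each of size at most $n$ and height at most $m$. Suppose that every integer $d$ satisfying $\rho(g(d))\leq1/k$ for all $g\in\mathcal G$ is a multiple of $N$. Then $w(k)>N$.
\end{lemma}

\begin{proof}
Set $L=k^{m^3+2}$, and note that $n^2(m+1)\leq k$ and $8n\leq k$.

Consider one $g\in\mathcal G$, with levels $\ell_a$. Call a unitriangular matrix of the same size \emph{graded} if its off-diagonal $(a,b)$ entries vanish unless $\ell_a<\ell_b$. The graded matrices form a group, as do the graded integer matrices. If $u$ and $\gamma$ are graded and $\ell_a<\ell_b$, then
\begin{equation}\label{product}
(u\gamma)_{ab}=\gamma_{ab}+\sum_{c:\,\ell_c>\ell_a}u_{ac}\gamma_{cb}.
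\end{equation}
Choosing the rows of $\gamma$ from the bottom up, we see that for each graded $u$ there is a unique graded integer matrix $\gamma$ such that all off-diagonal entries of $u\gamma$ lie in $[0,1)$. We call $u\gamma$ the \emph{reduction} of $u$. It does not change when $u$ is multiplied on the right by a graded integer matrix.

For $x\in\ZZ$, let $\kappa_g(x)$ be the array $(\lfloor Lh_{ab}\rfloor)_{a<b}$, where $h$ is the reduction of $g(x)$. The \emph{label} of $x$ is $\kappa(x)=(\kappa_g(x))_{g\in\mathcal G}$, and the \emph{word} of a pair $(x,d)\in\ZZ^2$ is $(\kappa(x+jd))_{0\leq j<k}$.

\medskip
\noindent\emph{Step 1: if $N\nmid d$, then no label occurs more than $m$ times in the word of $(x,d)$.}
Suppose that $\kappa(x+jd)$ is constant on a set $J=\{j_0<\cdots<j_m\}\subseteq\{0,\ldots,k-1\}$, and put $\Delta=\prod_{i<i'}(j_{i'}-j_i)\leq k^{m^2}$. For $f\colon J\to\RR$ and $1\leq r\leq m$, consider the divided difference
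\[\partial_rf=\sum_{i=0}^rf(j_i)\prod_{0\leq i'\leq r,\ i'\neq i}\frac1{j_i-j_{i'}}.\]
Let $1\leq e\leq m$. By Newton's interpolation formula, $f$ agrees with a polynomial of degree at most $e$ if and only if $\partial_rf=0$ for all $e<r\leq m$, and in that case $\partial_ef$ is its coefficient of degree $e$. If $f$ is integer-valued, then $\partial_rf\in\Delta^{-1}\ZZ$. Since $\partial_r$ kills constants, $|\partial_rf|\leq(m+1)/L<\Delta^{-1}$ whenever the values of $f$ lie in an interval of length $1/L$.

Fix $g\in\mathcal G$, and for $j\in J$ let $h(j)=g(x+jd)\gamma(j)$ be the reduction of $g(x+jd)$. The values of each entry $h_{ab}$ on $J$ lie in an interval of length $1/L$. We claim that whenever $e=\ell_b-\ell_a$ is positive, $\gamma_{ab}$ agrees on $J$ with a polynomial of degree at most $e$. Indeed, by \eqref{product} and induction on $e$, this is true of $h_{ab}-\gamma_{ab}$. For $e<r\leq m$, the number $\partial_r\gamma_{ab}=\partial_rh_{ab}$ is then a multiple of $\Delta^{-1}$ of absolute value less than $\Delta^{-1}$, so it vanishes. This proves the claim.

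We may therefore extend $\gamma$ and $h$ to matrices of polynomials satisfying $h(T)=g(x+Td)\gamma(T)$, in which every nonzero $(a,b)$ entry has degree at most $\ell_b-\ell_a$. Taking the coefficient of $T^{\ell_b-\ell_a}$ in each entry gives an identity $h^*=g(d)\gamma^*$ between graded matrices. Off the diagonal, $\gamma^*_{ab}\in\Delta^{-1}\ZZ$ and $|h^*_{ab}|\leq(m+1)/L$. Now multiply the $(a,b)$ entry of each of the three matrices by $\Delta^{\ell_b-\ell_a}$. This is conjugation by a diagonal matrix, so it preserves the identity. It turns $\gamma^*$ into an integer matrix and $g(d)$ into $g(\Delta d)$. Hence
\[\rho(g(\Delta d))\leq n^2(m+1)\Delta^m/L\leq1/k.\]
As this holds for every $g\in\mathcal G$, the prime $N$ divides $\Delta d$. All prime factors of $\Delta$ are less than $k$, so $N\mid d$.

\medskip
\noindent\emph{Step 2: there are at most $k^{6Fn^2m^4}$ words.}
We use the following standard fact. Given affine functions $f_1,\ldots,f_M$ on $\RR^D$, the set $\{i:f_i(\xi)\geq0\}$ takes at most $(M+1)^D$ values as $\xi$ ranges over $\RR^D$.\footnote{Pick one point $\xi$ for each value and add a small positive constant to every $f_i$. The chosen points then lie in distinct regions of an arrangement of at most $M$ hyperplanes, and there are at most $\sum_{i\leq D}\binom Mi\leq(M+1)^D$ regions.}

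Fix $g\in\mathcal G$. Given $(x,d)$, apply \eqref{product} to matrices of polynomials, again from the bottom row up. This yields a graded matrix $B(T)$ over $\ZZ[T]$ such that, for $\ell_a<\ell_b$, the $(a,b)$ entries of $B(T)$ and of $G(T)=g(x+Td)B(T)$ have degree at most $\ell_b-\ell_a$, and all coefficients of $G_{ab}$ lie in $[0,1)$. For $0\leq j<k$, the matrices $g(x+jd)$ and $G(j)$ have the same reduction, which we now write as $h(j)=G(j)\gamma(j)$. We have $|G(j)-I|\leq n^2(m+1)k^m\leq k^{m+1}$ and $G(j)^{-1}=\sum_{i=0}^m(I-G(j))^i$. The entries of $\gamma(j)=G(j)^{-1}h(j)$ are therefore at most $2k^{m(m+1)}$ in absolute value.

We count the possibilities for the integers $\gamma_{ab}(j)$ and $\lfloor Lh_{ab}(j)\rfloor$ one row at a time, starting from the bottom. Suppose that they have been specified for all $j$ in all rows below row $a$. For $\ell_b>\ell_a$ and $0\leq j<k$, the quantity
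\[t_{bj}=\sum_{c:\,\ell_c>\ell_a}G_{ac}(j)\gamma_{cb}(j)=h_{ab}(j)-\gamma_{ab}(j)\]
is then a known linear function of the coefficients in row $a$ of $G$, of which there are at most $2nm$. The integer $\lfloor Lt_{bj}\rfloor$ determines both $\gamma_{ab}(j)=-\lfloor t_{bj}\rfloor$ and $\lfloor Lh_{ab}(j)\rfloor$. Since $|t_{bj}|\leq3k^{m(m+1)}$, this integer is in turn determined by which of the inequalities $Lt_{bj}\geq i$ hold, for integers $i$ with $|i|\leq3Lk^{m(m+1)}$. The total number $M$ of these inequalities, over all $b$ and $j$, satisfies
\[M+1\leq8nk\cdot Lk^{m(m+1)}\leq k^{m^3+m^2+m+4}\leq k^{3m^3}.\]
By the fact above, there are at most $k^{6nm^4}$ possibilities for row $a$. Multiplying over the rows and over $g\in\mathcal G$ completes Step 2.

\medskip
Finally, color the finitely many labels independently and uniformly with two colors, and give each integer the color of its label. A $k$-AP in $\{1,\ldots,N\}$ has common difference not divisible by $N$. By Step 1 its word contains at least $k/m$ distinct labels, so this word is monochromatic with probability at most $2^{1-k/m}$. By Step 2, the probability that some such word is monochromatic is at most
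\[2^{6Fn^2m^4\log k+1-k/m}<1.\qedhere\]
\end{proof}

The family to which we apply Lemma~\ref{coloring} is supplied by the next lemma. From now on $R\geq36$ is a multiple of $4$, and for $s\geq0$ we write
\[P_s=R^{(R/4)^s},\qquad\varepsilon_s=2^{-s}R^{-2}.\]

\begin{lemma}\label{slow}
Let $s\geq0$ and $1\leq N<P_s^2$ be integers. There is a family $\mathcal G$ of at most $12^s$ homogeneous maps, each of size at most $2^{s+1}(R+1)$ and height at most $2^{s+1}$, such that every integer $d$ satisfying $\rho(g(d))\leq\varepsilon_s$ for all $g\in\mathcal G$ is a multiple of $N$.
\end{lemma}

The construction starts from the map $H\colon\RR^R\to U_{R+2}$ given by
\[H(y)=\begin{pmatrix}1&y^\tr&y^\tr y\\&I&2y\\&&1\end{pmatrix},\]
where blank entries are zero. It satisfies $H(y+y')=H(y)H(y')$ and takes integer vectors to integer matrices. We apply two kinds of operations to it, each defined on unitriangular matrices of every size at least three. Separating the first and last indices, write such a matrix as
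\[g=\begin{pmatrix}1&v&z\\&A&u\\&&1\end{pmatrix}.\]
Let $\lambda$ be a positive integer and let $q\in\ZZ^R$. Put $\sigma=q^\tr q$, and define a row vector and a column vector of length $R+2$ by
\[\alpha=(-q^\tr,\,-1,\,\sigma),\qquad\beta=(2q^\tr,\,-\sigma,\,1)^\tr.\]
They are chosen so that $\alpha\beta=0$. The two operations are
\[S_\lambda(g)=\begin{pmatrix}1&\lambda v&\lambda^2z\\&A&\lambda u\\&&1\end{pmatrix},\qquad
\Phi_q(g)=\begin{pmatrix}1&v&z\alpha&0&0\\&A&u\alpha&0&0\\&&I&\beta v&z\beta\\&&&A&u\\&&&&1\end{pmatrix}.\]
Thus $\Phi_q$ joins two copies of $g$ along a middle block of size $R+2$. A \emph{chain} is a composition of such operations, possibly the empty one. A chain $C$ has \emph{stretch at most} $K$ if $|C(g)-I|\leq K|g-I|$ for all $g$ of all sizes. We need four properties.
\begin{enumerate}[(a)]
\item\label{f:hom} Every chain is a group homomorphism and takes integer matrices to integer matrices. Indeed, $S_\lambda$ is conjugation by a diagonal matrix. In $\Phi_q(g_1)\Phi_q(g_2)$, each of the four upper right blocks contains the factor $\alpha\beta=0$. The other blocks agree with those of $\Phi_q(g_1g_2)$, because $g_1g_2$ has blocks $A=A_1A_2$, $v=v_2+v_1A_2$, $u=A_1u_2+u_1$, and $z=z_2+v_1u_2+z_1$.

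\item\label{f:stretch} The operation $S_\lambda$ has stretch at most $\lambda^2$, and $\Phi_q$ has stretch at most $|\alpha|+|\beta|$. Stretch bounds multiply under composition.

\item\label{f:size} If $g(x)$ is homogeneous of size $n$ and height $m$, then so is $S_\lambda(g(x))$, while $\Phi_q(g(x))$ is homogeneous of size $2n+R$ and height $2m$. For the latter, keep the levels in the first copy, put the middle block at level $m$, and add $m$ to the levels in the second copy.

\item\label{f:scale} We have $S_\lambda(H(y))=H(\lambda y)$.
\end{enumerate}
We also use the following observation, valid for any vector or number $y$ and integers $P\geq3$ and $r\geq0$:
\begin{equation}\label{digits}
\text{if }\|P^ty\|\leq P^{-2}\text{ for all integers }0\leq t\leq r,\text{ then }\|y\|\leq P^{-r-2}.
\end{equation}
To see this, translate $y$ by an integer vector so that $|y|=\|y\|$. If $t<r$ and $|P^ty|\leq P^{-2}$, then $|P^{t+1}y|<1/2$, and so $|P^{t+1}y|=\|P^{t+1}y\|\leq P^{-2}$. By induction, $|P^ry|\leq P^{-2}$.

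Here is the idea behind Lemma~\ref{slow}. Suppose we have a set of chains $C$ such that smallness of all the numbers $\rho(C(H(y)))$ forces $\|y\|\leq P^{-2}$. Applied to the vector $(X,PX,\ldots,P^{R-1}X)$, these tests force $\|X\|\leq P^{-R-1}$. If $X=y^\tr y$ and $y$ is already known to be small, this bounds all $R$ coordinates of $y$ at once by $P^{-R/2}$. The number of digits we control has thus been multiplied by $R/4$. The difficulty is that $y\mapsto y^\tr y$ is not a homomorphism, and is not even defined modulo one. We get around this by showing that, after a small perturbation, $\Phi_q(H(y))$ contains $H(Xq)$ in a way that every chain respects.

To make this precise, call $g'$ a \emph{section} of $g\in U_n$ if there is a function $\tau\colon\{1,\ldots,n\}\to\{-1,0,1\}$ with $\tau(1)=\tau(n)=0$ such that $g_{ab}=0$ whenever $\tau(a)>\tau(b)$, and $g'$ is the principal submatrix of $g$ on $\tau^{-1}(0)$. We only consider sections of size at least three.

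\begin{lemma}\label{section}
If $g'$ is a section of $g$ and $C$ is a chain with $\rho(C(g))<1$, then $\rho(C(g'))\leq\rho(C(g))$.
\end{lemma}

\begin{proof}
The function $\tau$ also exhibits $S_\lambda(g')$ as a section of $S_\lambda(g)$. For $\Phi_q$, use $\tau$ on both copies of $g$ and give the middle block the value $0$. Since $\tau(1)=\tau(n)=0$, every nonzero entry of $\Phi_q(g)$ is a multiple of an entry of $g$ whose row and column have the same respective values of $\tau$. Hence $\Phi_q(g')$ is a section of $\Phi_q(g)$. It follows that $C(g')$ is a section of $C(g)$, so it is enough to treat the empty chain.

Choose $\gamma\in\Gamma_n$ with $|g\gamma-I|=\rho(g)<1$. We show by downward induction on $a$ that $\gamma_{ab}=0$ whenever $\tau(a)>\tau(b)$. For such a pair, consider
\[(g\gamma)_{ab}=\gamma_{ab}+\sum_{c>a}g_{ac}\gamma_{cb}.\]
If $\tau(c)<\tau(a)$, then $g_{ac}=0$. Otherwise $\tau(c)>\tau(b)$, and $\gamma_{cb}=0$ by induction. Thus $\gamma_{ab}=(g\gamma)_{ab}$ is an integer of absolute value less than $1$, and so it is zero. Consequently, if $\gamma'$ is the principal submatrix of $\gamma$ on $\tau^{-1}(0)$, then $g'\gamma'$ is the corresponding submatrix of $g\gamma$. This gives $\rho(g')\leq|g'\gamma'-I|\leq\rho(g)$.
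\end{proof}

\begin{lemma}\label{square}
Let $q\in\ZZ^R$, let $y\in\RR^R$ satisfy $|y|\leq1$, and put $X=y^\tr y$. There is a unitriangular matrix $\eta$ with $|\eta-I|\leq5|y|$ such that $H(Xq)$ is a section of $\eta\,\Phi_q(H(y))$.
\end{lemma}

\begin{proof}
With the middle block split into parts of sizes $R,1,1$, we have
\[\Phi_q(H(y))=\begin{pmatrix}
1&y^\tr&-Xq^\tr&-X&\sigma X&0&0\\
&I&-2yq^\tr&-2y&2\sigma y&0&0\\
&&I&0&0&2qy^\tr&2Xq\\
&&&1&0&-\sigma y^\tr&-\sigma X\\
&&&&1&y^\tr&X\\
&&&&&I&2y\\
&&&&&&1
\end{pmatrix}.\]
Call the block rows $r_1,\ldots,r_7$. Replace $r_1$, $r_5$, and $r_6$ by
\begin{align*}
r_1-y^\tr r_2-Xr_4&=(1,\ 0,\ Xq^\tr,\ 0,\ -\sigma X,\ \sigma Xy^\tr,\ \sigma X^2),\\
r_5-Xr_7&=(0,\ 0,\ 0,\ 0,\ 1,\ y^\tr,\ 0),\\
r_6-2y\,r_7&=(0,\ 0,\ 0,\ 0,\ 0,\ I,\ 0),
\end{align*}
respectively. This is left multiplication by a unitriangular matrix $\eta$ with $|\eta-I|=3|y|+2X\leq5|y|$.

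Let $\tau$ take the values $0,-1,0,-1,1,1,0$ on the seven blocks. In the new matrix, block rows $1,3,7$ vanish in block columns $2,4$, and block rows $5,6$ vanish outside block columns $5,6$. The principal submatrix on blocks $1,3,7$ is therefore a section. Since $\sigma=q^\tr q$, it equals
\[\begin{pmatrix}1&Xq^\tr&\sigma X^2\\&I&2Xq\\&&1\end{pmatrix}=H(Xq).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{slow}]
By induction on $s$, we construct a set $\mathcal C_s$ of at most $12^s$ chains, each composed of $s$ operations and of stretch at most $P_s^9$, such that for every $y\in\RR^R$,
\begin{equation}\label{test}
\text{if }\rho(C(H(y)))\leq\varepsilon_s\text{ for all }C\in\mathcal C_s,\text{ then }\|y\|\leq P_s^{-2}.
\end{equation}

Let $\mathcal C_0$ consist of the empty chain. Suppose that $|H(y)\gamma-I|\leq\varepsilon_0<1$ with $\gamma\in\Gamma_{R+2}$. The central $R\times R$ blocks of $H(y)\gamma$ and $\gamma$ coincide, so both equal $I$. The middle part of the first row of $H(y)\gamma$ is then $y^\tr$ plus an integer vector. Hence $\|y\|\leq\varepsilon_0=P_0^{-2}$.

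Given $\mathcal C_s$, write $P=P_s$ and $q=(1,P,\ldots,P^{R-1})^\tr$, and set
\[\mathcal C_{s+1}=\{C\circ S_{P^t}:C\in\mathcal C_s,\ 0\leq t\leq10\}\cup\{C\circ\Phi_q:C\in\mathcal C_s\}.\]
For this $q$ we have $|\alpha|+|\beta|=3|q|+2\sigma+2\leq7\sigma\leq14P^{2R-2}\leq P^{2R}$. Also $P^{20}\leq P^{2R}$. By \eqref{f:stretch} and $R\geq36$, every chain in $\mathcal C_{s+1}$ has stretch at most $P^{9+2R}\leq P^{9R/4}=P_{s+1}^9$.

Suppose that $\rho(C'(H(y)))\leq\varepsilon_{s+1}$ for all $C'\in\mathcal C_{s+1}$. By \eqref{f:hom}, this hypothesis is unaffected by adding an integer vector to $y$, so we may assume that $|y|=\|y\|$. From \eqref{f:scale} and \eqref{test} we get $\|P^ty\|\leq P^{-2}$ for $0\leq t\leq10$. Then \eqref{digits} gives $|y|\leq P^{-12}$.

Take $X$ and $\eta$ from Lemma~\ref{square}, and let $C\in\mathcal C_s$. The stretch bound gives $|C(\eta)-I|\leq5P^{-3}$. By hypothesis, there is a unitriangular integer matrix $\gamma$ such that $h=C(\Phi_q(H(y)))\gamma$ satisfies $|h-I|\leq\varepsilon_{s+1}$. Since $C$ is a homomorphism,
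\begin{align*}
\rho\bigl(C(\eta\,\Phi_q(H(y)))\bigr)\leq|C(\eta)h-I|&\leq|h-I|+|C(\eta)-I|\,(1+|h-I|)\\
&\leq\varepsilon_{s+1}+10P^{-3}\leq\varepsilon_s,
\end{align*}
where the last inequality uses $P\geq2^sR$ and $R\geq20$. Lemmas~\ref{section} and~\ref{square} now yield $\rho(C(H(Xq)))\leq\varepsilon_s$.

This holds for every $C\in\mathcal C_s$, so \eqref{test} gives $\|Xq\|\leq P^{-2}$. In particular $\|P^tX\|\leq P^{-2}$ for $0\leq t\leq R-1$. Since $0\leq X<1/2$, it follows from \eqref{digits} that $X\leq P^{-R-1}$. By the Cauchy--Schwarz inequality and $R\leq P$,
\[|y|\leq\sqrt{RX}\leq P^{-R/2}=P_{s+1}^{-2}.\]
This completes the induction.

Now let $e_1\in\RR^R$ be the first standard basis vector, and let $\mathcal G$ consist of the maps
\[x\mapsto C(H(xe_1/N)),\qquad C\in\mathcal C_s.\]
The map $x\mapsto H(xe_1/N)$ is homogeneous of size $R+2$, with levels $0,1,\ldots,1,2$. By \eqref{f:size}, each operation preserves homogeneity and at most doubles both the height and the sum of the size and $R$. The maps in $\mathcal G$ thus have the required sizes and heights. If $\rho(g(d))\leq\varepsilon_s$ for all $g\in\mathcal G$, then \eqref{test} gives $\|d/N\|\leq P_s^{-2}<1/N$, and so $N\mid d$.
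\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{main}]
For large $k$, set
\[R=4\lceil k^{1/4}\rceil,\qquad s=\Bigl\lfloor\frac{\log k}{22}\Bigr\rfloor,\qquad m=2^{s+1},\qquad n=m(R+1),\qquad F=12^s.\]
Then $R\geq36$, $P_s\geq k$, and $\varepsilon_s\geq1/k$. By Bertrand's postulate there is a prime $N$ with $P_s<N<P_s^2$. Since $12\cdot2^7<2^{10.6}$ and $10.6/22+1/2<0.99$, we have
\begin{equation}\label{budget}
7Fn^2m^5\log k=O\bigl((12\cdot2^7)^sk^{1/2}\log k\bigr)\leq k^{0.99}.
\end{equation}
The family given by Lemma~\ref{slow} therefore satisfies the hypotheses of Lemma~\ref{coloring}, and
\[w(k)>N>R^{(R/4)^s}\geq2^{k^{s/4}}\geq2^{k^{(\log k)/100}}.\qedhere\]
\end{proof}

We close with two extensions and a comment on what remains open.

\begin{remark}
Each $g\in\mathcal G$ satisfies $g(x+N)=g(x)g(N)$, and $g(N)$ is a graded integer matrix. The labels are thus periodic modulo $N$. Taking the union bound in Lemma~\ref{coloring} over the words of all pairs $(x,d)$ with $N\nmid d$, we obtain a two-coloring of $\ZZ/N\ZZ$ in which no $k$-AP with nonzero difference is monochromatic. So Theorem~\ref{main} also holds for the cyclic van der Waerden number $w_{\mathrm{cyc}}(k)$ of \cite{CFS}.
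\end{remark}

\begin{remark}
The coloring can be made nearly balanced on every progression. Let $2\leq r\leq k$, and color the labels independently and uniformly with $r$ colors. By Step 1 and Hoeffding's inequality, the number of terms of a given color in a given $k$-AP in $\{1,\ldots,N\}$ differs from $k/r$ by more than $k^{0.995}$ with probability at most $2\exp(-2k^{0.99}/m)$. By Step 2 and \eqref{budget}, there are at most $2^{k^{0.99}/m}$ words. Hence, for large $k$, there is an $r$-coloring in which every color appears $k/r\pm k^{0.995}$ times in every such progression. Taking $r=\lceil k^{0.004}\rceil$ and discarding the smallest color class leaves a subset of $\{1,\ldots,N\}$ of density at least $1-k^{-0.004}$ that contains no $k$-AP.
\end{remark}

\begin{remark}
We have not optimized the constant $1/100$. The factor $\log k$ in the exponent reflects the number of times the height can double before it reaches $k$, and the same doubling limits Rankin's construction \cite{Ran}. Theorem~\ref{main} says that $\log\log w(k)=\Omega((\log k)^2)$. This is still far from Gowers's upper bound, and we do not know whether it is the true order of growth.
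\end{remark}

\begin{thebibliography}{99}

\bibitem{Beh} F.~A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{32} (1946), 331--332.

\bibitem{BL} V. Bergelson and A. Leibman, Distribution of values of bounded generalized polynomials, \emph{Acta Math.} \textbf{198} (2007), 155--230.

\bibitem{Ber} E.~R. Berlekamp, A construction for partitions which avoid long arithmetic progressions, \emph{Canad. Math. Bull.} \textbf{11} (1968), 409--414.

\bibitem{CFS} M. Campos, J. Fox, and C. Schildkraut, A new lower bound for two-color van der Waerden numbers, arXiv:2608.20824 (2026).

\bibitem{Erd} P. Erd\H{o}s, A survey of problems in combinatorial number theory, \emph{Ann. Discrete Math.} \textbf{6} (1980), 89--115.

\bibitem{ER} P. Erd\H{o}s and R. Rado, Combinatorial theorems on classifications of subsets of a given set, \emph{Proc. London Math. Soc.} (3) \textbf{2} (1952), 417--439.

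\bibitem{FH} J. Fox and Z. Hunter, Three-color van der Waerden numbers grow super-exponentially, arXiv:2606.02541 (2026).

\bibitem{Gow} W.~T. Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} \textbf{11} (2001), 465--588.

\bibitem{Gra} R. Graham, Some of my favorite problems in Ramsey theory, \emph{Integers} \textbf{7} (2007), no.~2.

\bibitem{HSY} W. Huang, S. Shao, and X. Ye, Nil Bohr$_0$-sets, Poincar\'e recurrence and generalized polynomials, arXiv:1109.3636 (2011).

\bibitem{KS} J. Kozik and D. Shabanov, Improved algorithms for colorings of simple hypergraphs and applications, \emph{J. Combin. Theory Ser. B} \textbf{116} (2016), 312--332.

\bibitem{OAI} OpenAI, Quantitative superexponential bounds for van der Waerden numbers, preprint dated September 23, 2026, \url{https://github.com/openai/math}.

\bibitem{Ran} R.~A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{65} (1961), 332--344.

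\bibitem{vdW} B.~L. van der Waerden, Beweis einer Baudetschen Vermutung, \emph{Nieuw Arch. Wisk.} \textbf{15} (1927), 212--216.

\end{thebibliography}

\end{document}
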